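\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tbr}[1]{\langle #1\rangle}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Tc}{\mathcal T}
\newcommand{\id}{\mathrm{id}}
\title{The center stable manifold of the ground state for the energy critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the focusing energy critical Schr\"odinger equation, in every dimension $d\ge3$ and without symmetry, we prove that the solutions which remain near the ground states form a $C^1$ manifold of codimension one in the energy space. This manifold contains solutions which concentrate, and all nearby solutions on one side of it scatter. At arbitrary energy, we show that the data whose solutions resolve into bubbles and radiation, with a single ground state at the smallest scale, lie on countably many Lipschitz hypersurfaces. The proofs rest on an invariant cone for the difference of two solutions, measured in a weak norm which moves with the soliton.
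\end{abstract}

\section{Introduction}

We study the focusing energy critical nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad p=\frac{d+2}{d-2},
\end{equation}
where $u=u(t,x)$ is complex valued, $x\in\R^d$ and $d\ge3$. The energy
\[
E(u)=\int_{\R^d}\Bigl(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\Bigr)dx
\]
is conserved, and the Cauchy problem is locally well-posed in $H=\dot H^1(\R^d)$, see \cite{CW,TV,KV2}. We write $[0,T_+)$ for the forward lifespan of a solution. A solution \emph{scatters} if $T_+=\infty$ and $\norm{u(t)-e^{it\Delta}v}_H\to0$ for some $v\in H$.

The equation \eqref{NLS} has the stationary ground state
\[
W(x)=\Bigl(1+\frac{|x|^2}{d(d-2)}\Bigr)^{-\frac{d-2}2}.
\]
Kenig and Merle \cite{KM} proved that radial solutions with smaller energy and smaller gradient than $W$ scatter for $d=3,4,5$. Scattering without symmetry was obtained by Killip and Visan \cite{KV1} for $d\ge5$ and by Dodson \cite{D} for $d=4$. The radial solutions with $E(u)=E(W)$ were studied by Duyckaerts and Merle \cite{DM} for $d\le5$ and by Li and Zhang \cite{LZ} for $d\ge6$. They found two solutions $U^\pm$ which emanate from $W$ at $t=-\infty$. The solution $U^-$ scatters, while $U^+$ has larger gradient than $W$ and blows up if $d\ge5$.

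Slightly above $E(W)$, Nakanishi and Roy \cite{NR} classified the radial solutions in $d=3$ according to whether they stay near the ground states. Those which stay can behave in many ways. Ortoleva and Perelman \cite{OP} constructed solutions whose scale tends to zero or to infinity in infinite time, and Schmid \cite{Sc} constructed solutions which concentrate in finite time. At higher energy, Jendrej \cite{J} constructed two-bubble solutions for $d\ge7$.

One expects the solutions which stay near an unstable soliton to form a center stable manifold. Bates and Jones \cite{BJ} constructed such manifolds by the graph transform. For the three dimensional cubic Schr\"odinger equation we refer to Schlag \cite{S}, Beceanu \cite{B} and Nakanishi and Schlag \cite{NS1}. To handle translations in the energy space, Nakanishi and Schlag \cite{NS2} introduced the mobile distance for the Klein--Gordon equation. Among energy critical problems, Krieger, Nakanishi and Schlag \cite{KNS} constructed the manifold for the wave equation in dimensions three and five, and Collot, Merle and Rapha\"el \cite{CMR} described the flow near $W$ for the heat equation in large dimensions. For \eqref{NLS}, to our knowledge, the set of solutions staying near the ground states was not known to be a manifold in the energy space, even for radial data. The purpose of this paper is to prove this in all dimensions.

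We need some notation. Let $\G$ be the group of the isometries of $H$ given by
\[
(gu)(x)=e^{i\theta}\lambda^{-\frac{d-2}2}u\Bigl(\frac{x-y}\lambda\Bigr),\qquad \theta\in\R/2\pi\mathbb Z,\quad\lambda=\lambda(g)>0,\quad y\in\R^d .
\]
We put
\[
D(u)=\inf_{g\in\G}\norm{u-gW}_H,\qquad N(\varepsilon)=\{u\in H;\ D(u)<\varepsilon\}.
\]
The linearization at $W$ has an unstable eigenfunction $Y_+$. The coefficient $a(h)$ of $Y_+$ in $h\in H$ is defined in \eqref{ab} below.

\begin{theorem}\label{thm-main}
Let $d\ge3$. There exist $\varepsilon_0,\delta,C>0$ and a partition $N(\varepsilon_0)=\Omega_-\cup\M\cup\Omega_+$ into $\G$-invariant sets, with $\Omega_\pm$ open, such that the following hold. Here $u$ denotes the solution with data $u_0\in N(\varepsilon_0)$.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item $\M$ is a $C^1$ submanifold of $H$ of codimension one. It contains $\G W$, its tangent space at $W$ is $\ker a$, and it is the boundary in $N(\varepsilon_0)$ of each of $\Omega_\pm$.
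\item $u_0\in\M$ if and only if $D(u(t))<\delta$ for all $t\in[0,T_+)$.
\item If $u_0\in\M$, then $D(u(t))\le CD(u_0)$ for all $t\in[0,T_+)$, and $u(t)\in\M$ whenever $u(t)\in N(\varepsilon_0)$.
\item If $u_0\in\Omega_-$, then $u$ is forward global and scatters.
\item Solutions from $\Omega_+$ leave along $U^+$: for each $\tau$ in the lifespan of $U^+$ and each $\eta>0$ there is $\varepsilon>0$ such that, if $u_0\in\Omega_+\cap N(\varepsilon)$, then $\norm{g^{-1}u(t)-U^+(\tau)}_H<\eta$ for some $t\in[0,T_+)$ and $g\in\G$.
\end{enumerate}
\end{theorem}

\begin{remark}
The time $T_+$ in (ii) and (iii) may be finite. Thus $\M$ contains the solutions of \cite{OP,Sc} with small remainder, from some time on. Solutions on $\M$ do not scatter, because their $L^{p+1}$ norm stays away from zero. Hence $\M$ is part of the boundary of the set of scattering data. We do not determine the final behavior of the solutions from $\Omega_+$.
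\end{remark}

The second theorem has no smallness assumption. Let $\mathcal B$ be the set of $u_0\in H$ whose solution satisfies, as $t\to T_+$,
\begin{equation}\label{resol}
u(t)=g(t)W+\sum_{j=1}^Jg_j(t)\varphi_j+v(t)+o(1)\ \text{ in }H,\qquad\frac{\lambda(g(t))}{\lambda(g_j(t))}\to0,
\end{equation}
for some $J\ge0$, $\varphi_j\in H$ and $g(t),g_j(t)\in\G$. Here, for some $v_*\in H$, either $T_+=\infty$ and $v(t)=e^{it\Delta}v_*$, or $T_+<\infty$, $v(t)=v_*$ and $\lambda(g(t))\to0$. A \emph{Lipschitz hypersurface} is a set $\{\psi+\phi(\psi)e;\ \psi\perp e\}$ with $e\ne0$ and $\phi$ real valued and Lipschitz.

\begin{theorem}\label{thm-large}
Let $d\ge3$. The set $\mathcal B$ is contained in a countable union of Lipschitz hypersurfaces of $H$. In particular it is meagre, and it is null for every nondegenerate Gaussian measure on $H$. The same holds in the space of radial functions, with $g(t)$ centered at the origin.
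\end{theorem}

\begin{remark}
For radial solutions, \eqref{resol} covers every decomposition with at least one bubble that is allowed by the soliton resolution conjecture. So the radial conjecture would imply that, outside a meagre set of data, every radial solution bounded in $H$ scatters. Theorem \ref{thm-large} does not cover several bubbles which share the smallest scale.
\end{remark}

There are three difficulties. First, the action of $\G$ on $H$ is not Lipschitz, and the scale may tend to zero in finite time. Second, for $d>6$ the derivative $f'$ is only H\"older continuous, so the usual Lipschitz estimate for the difference of two solutions in $H$ is not available. Third, there is no finite speed of propagation with which to remove a large remainder.

Following the idea of the mobile distance \cite{NS2}, we compare two solutions in a distance which is weaker than the energy norm. As in the ignition lemma of \cite{KNS}, we use the frame of one of the two solutions. Our distance is the norm of $\dot H^1+L^2$ in this frame. In this norm the equation for the difference is a perturbation of the linearized equation at $W$ as soon as both solutions are close to $W$ in the scattering norm on one time window. No derivative of $f'$ and no smallness in $H$ is needed. The linearized energy is not defined on $\dot H^1+L^2$, and we replace it by a compactness argument. To identify the solutions off the manifold we compare them with $U^\pm$, in the spirit of \cite{CMR}. In particular, no scattering theorem for nonradial data is used.

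Section 2 recalls the Cauchy theory and the spectral decomposition. Section 3 proves the cone property for the difference of solutions. In Section 4 we construct $\M$ as a Lipschitz graph and study the solutions off $\M$. The $C^1$ regularity is proved in Section 5, and Theorem \ref{thm-large} in Section 6.

\section{Preliminaries}

We regard $H$ as a real Hilbert space and put $\tbr{u,v}=\operatorname{Re}\int u\bar v\,dx$. Let
\[
q=\frac{2(d+2)}{d-2},\qquad S(I)=L^q(I\times\R^d).
\]
For a solution $u$, a time $t$ and $g\in\G$, we define the solution
\[
u_{t,g}(s)=g^{-1}u(t+\lambda(g)^2s).
\]
This rescaling preserves the $S$ norm on corresponding intervals. We fix a left invariant Riemannian distance $\varrho$ on $\G$. Its closed balls are compact.

We use the following form of the Cauchy theory, see \cite{CW,TV} and \cite[Section 3]{KV2}.

\begin{proposition}\label{prop-cauchy}
Each $u_0\in H$ has a unique maximal solution $u\in C([0,T_+);H)$ which belongs to $S(I)$ for compact $I\subset[0,T_+)$. If $u\in S([0,T_+))$, then $u$ scatters.

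Let $v\in L^\infty(I;H)\cap S(I)$ be a solution on $I=[0,t_1]$ or $I=[0,\infty)$. If $u_n(0)$ is bounded in $H$ and $\norm{e^{it\Delta}(u_n(0)-v(0))}_{S(I)}\to0$, then the solutions $u_n$ exist on $I$ for large $n$, and $u_n\to v$ in $S(I)$. If $u_n(0)\to v(0)$ in $H$, then also $u_n\to v$ in $L^\infty(I;H)$.
\end{proposition}

Let $f'$ be the real derivative of $f$, and let
\[
L=E''(W)=-\Delta-f'(W),\qquad A=-iL .
\]
The linearization of \eqref{NLS} at $W$ is $h_t=Ah$. Let $Z_1,\dots,Z_{d+2}$ denote the generators $i$, $\frac{d-2}2+x\cdot\nabla$, $\partial_1,\dots,\partial_d$ of $\G$. In the next proposition, (i) follows from the sharp Sobolev inequality and the nondegeneracy of $W$ \cite{R,BE}. Parts (ii) and (iii) are proved in \cite{DM} for $d\le5$ and in \cite{LZ} for $d\ge6$; we have reversed time.

\begin{proposition}\label{prop-spec}
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
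\item The kernel of $L$ in $H$ is spanned by the $Z_jW$. If $(h,W)_H=0$, then $\tbr{Lh,h}\ge0$.
\item There are $e_0>0$ and a radial Schwartz function $Y_+\ne0$ with $AY_+=e_0Y_+$.
\item For a suitable sign of $Y_+$, there are solutions $U^\pm$ with $E(U^\pm)=E(W)$ and
\[
\norm{U^\pm(t)-W\mp e^{e_0t}Y_+}_H=o(e^{e_0t})\quad\text{as }t\to-\infty .
\]
The solution $U^-$ is global, bounded in $H$, and belongs to $S([0,\infty))$.
\end{enumerate}
\end{proposition}

Let $Y_-$ be a nonzero real multiple of $\overline{Y_+}$. Then $AY_-=-e_0Y_-$ and $\tbr{LY_\pm,Y_\pm}=0$. The plane spanned by $Y_\pm$ meets $\ker L$ only at $0$.

We claim that $\tbr{LY_+,Y_-}\ne0$. Otherwise this plane contains some $h\ne0$ with $(h,W)_H=0$ and $\tbr{Lh,h}=0$. By (i), $Lh$ annihilates the orthogonal complement of $W$. It also annihilates $W$, because $LW=(p-1)\Delta W$. Thus $Lh=0$, a contradiction.

We normalize $Y_-$ by $\tbr{LY_+,Y_-}=-1$ and define
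\begin{equation}\label{ab}
a(h)=-\tbr{LY_-,h},\qquad b(h)=-\tbr{LY_+,h},\qquad\Pi h=h-a(h)Y_+ .
\end{equation}
The functionals $a,b$ are given by Schwartz functions and vanish on $\ker L$. They satisfy $a(Y_+)=b(Y_-)=1$, $a(Y_-)=b(Y_+)=0$, $a(Ah)=e_0a(h)$ and $b(Ah)=-e_0b(h)$.

\begin{lemma}\label{lem-coer}
For $h\in H$ we have $\operatorname{dist}_H(h,\ker L)^2\lesssim\tbr{Lh,h}+(a(h)+b(h))^2$.
\end{lemma}

\begin{proof}
Write $h=aY_++bY_-+\gamma$ with $a=a(h)$ and $b=b(h)$. The right hand side equals $a^2+b^2+\tbr{L\gamma,\gamma}$. By Proposition \ref{prop-spec} (i), $L$ has at most one negative direction, and the plane spanned by $Y_\pm$ contains one. As $\gamma$ is $L$-orthogonal to this plane, $\tbr{L\gamma,\gamma}\ge0$, with equality only if $\gamma\in\ker L$. So the right hand side is a nonnegative quadratic form with null space $\ker L$. It is a compact perturbation of $\norm h_H^2$, and the lemma follows.
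\end{proof}

\begin{lemma}\label{lem-mod}
There is $\delta_1>0$ such that each $u\in N(\delta_1)$ has a unique decomposition $u=g(W+h)$ with $\norm h_H=D(u)$. It depends continuously on $u$, and
\begin{equation}\label{energy}
\norm h_H^2\lesssim E(u)-E(W)+a(h)^2+b(h)^2 .
\end{equation}
Along a solution in $N(\delta_1)$, with the time $s$ defined by $ds=\lambda(g)^{-2}dt$ and with $\sigma=\min\{2,p\}>1$, we have
\begin{equation}\label{ode}
|\partial_sa(h)-e_0a(h)|+|\partial_sb(h)+e_0b(h)|\lesssim\norm h_H^\sigma .
\end{equation}
If $u(t)\in N(\delta_1)$ for all $t\in[0,T_+)$, then $s\to\infty$ as $t\to T_+$.
\end{lemma}

\begin{proof}
The map $g\mapsto gW$ is a smooth proper embedding, $\G$ acts by isometries, and the tangent space of $\G W$ at $W$ is $\ker L$. So the nearest point $gW$ is unique and continuous on a uniform neighborhood, and $(h,Z_jW)_H=0$. Since $E$ is $C^2$ and $E'(W)=0$, Lemma \ref{lem-coer} gives \eqref{energy}.

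Along a solution $u_t$ is continuous in $\dot H^{-1}$, so $g(t)$ is $C^1$ by the implicit function theorem. We have
\[
\partial_sh=Ah+i\bigl(f(W+h)-f(W)-f'(W)h\bigr)+\sum_j\omega_jZ_j(W+h),
\]
where the $\omega_j$ are the modulation speeds; one of them is $\partial_s\log\lambda$. The second term is $O(\norm h_H^\sigma)$ in $L^{\frac{2d}{d+2}}$. Pairing with $\Delta Z_kW$, which is a symbol of order at most $-d-2$, we get $|\omega_j|\lesssim\norm h_H$. Pairing with $LY_\mp$ and using $a(Z_jW)=b(Z_jW)=0$, we get \eqref{ode}.

If $s$ stays bounded, then $\lambda$ stays in a compact subset of $(0,\infty)$, and $T_+<\infty$. But for small $\delta_1$, Proposition \ref{prop-cauchy} gives $T_+\ge t+\lambda(g(t))^2$ for all $t<T_+$. This is a contradiction.
\end{proof}

\section{The difference of two solutions}

Let $X=\dot H^1+L^2$, with the norm
\[
\norm h_X=\bigl\lVert\min\{|\xi|,1\}\,\widehat h\bigr\rVert_{L^2}.
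\]
Then $\norm h_X\le\norm h_H$, the Schwartz functions are dense in $X$, and they define bounded functionals on $X$. The operator $e^{it\Delta}$ is an isometry of $X$, and a change of variables gives
\begin{equation}\label{gX}
\norm{gh}_X\le\max\{1,\lambda(g)\}\norm h_X .
\end{equation}
We consider the equation
\begin{equation}\label{lin}
ih_t+\Delta h+Vh=0,
\end{equation}
where $V(t,x)$ is a real linear map of $\mathbb C$. We write $\norm V_I$ for its norm in $L^{\frac{d+2}2}(I\times\R^d)$.

\begin{lemma}\label{lem-lin}
Let $I=[0,t_1]$ and $\norm V_I,\norm{V'}_I\le m$. The equation \eqref{lin} has an invertible propagator $\Theta_V(t)$ on $X$, and for $t\in I$
\[
\norm{\Theta_V(t)}\le C,\qquad\norm{\Theta_V(t)-\Theta_{V'}(t)}\le C\norm{V-V'}_I,\qquad C=C(m,t_1).
\]
If $u,\tilde u$ solve \eqref{NLS} on $I$, then $\tilde u(t)-u(t)=\Theta_V(t)(\tilde u(0)-u(0))$ with
\[
V=V[u,\tilde u]=\int_0^1f'(u+\theta(\tilde u-u))\,d\theta .
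\]
The map $(u,\tilde u)\mapsto V[u,\tilde u]$ is continuous from $S(I)^2$ to $L^{\frac{d+2}2}(I\times\R^d)$.
\end{lemma}

\begin{proof}
Let $q_0=2(d+2)/d$ and $Z=L^{q_0}(I\times\R^d)+L^\infty(I;L^{p+1})$. Splitting $h_0$ at $|\xi|=1$ and using the Strichartz and Sobolev inequalities, we get $\norm{e^{it\Delta}h_0}_Z\lesssim\norm{h_0}_X$.

Define $q_1$ by $\frac1{q_1}=\frac12-\frac{d-2}{d(d+2)}$. The pairs $(q_0,q_0)$ and $(q,q_1)$ are Strichartz admissible. By H\"older's inequality, multiplication by $V$ maps $L^{q_0}_{t,x}$ to $L^{q_0'}_{t,x}$. It maps $L^\infty_tL^{p+1}_x$ to $L^{(d+2)/2}_tL^{q_1'}_x$, which is contained in $L^{q'}_tL^{q_1'}_x$ because $I$ is bounded. Therefore
\[
\Bigl\lVert\int_0^te^{i(t-t')\Delta}(Vh)(t')\,dt'\Bigr\rVert_{C(I;L^2)\cap L^{q_0}_{t,x}}\lesssim_{t_1}\norm V_I\norm h_Z .
\]
Dividing $I$ into a bounded number of intervals on which $V$ is small, we obtain a unique solution in $C(I;X)\cap Z$, in both directions of time, and the two estimates.

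The difference $\tilde u-u$ belongs to $L^\infty(I;L^{p+1})\subset Z$ and solves \eqref{lin}. The last statement holds because $f'$ is continuous, $|f'(z)|\lesssim|z|^{p-1}$, and $(p-1)\frac{d+2}2=q$.
\end{proof}

We write $e^{tA}=\Theta_{f'(W)}(t)$. By density $a(e^{tA}h)=e^{e_0t}a(h)$ on $X$, so $\Pi$ commutes with $e^{tA}$.

\begin{lemma}\label{lem-growth}
In the operator norm of $X$, we have $\limsup_{n\to\infty}\norm{e^{nA}\Pi}^{1/n}\le1$.
\end{lemma}

\proof
First we show that $e^A-e^{i\Delta}$ is compact on $X$. By Lemma \ref{lem-lin} we may replace $f'(W)$ by a time independent $V\in C_0^\infty$. Then Gronwall's inequality gives
\[
\norm{(\Theta_V(1)-e^{i\Delta})h}_{L^2}\lesssim\norm{Ve^{it\Delta}h}_{L^2([0,1]\times\R^d)} .
\]
The map $h\mapsto Ve^{it\Delta}h$ from $X$ to $L^2([0,1]\times\R^d)$ is compact on the frequencies $|\xi|\le n$, by the Arzel\`a--Ascoli theorem. On the frequencies $|\xi|>n$ its norm is $O(n^{-1/2})$, by the local smoothing estimate \cite{CS}. Hence it is compact.

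Next let $h_0$ be a Schwartz function and $h(t)=e^{tA}\Pi h_0$. This solution lies in every $H^k$, and $\tbr{Lh,h}$ is conserved. Moreover $a(h)=0$, and $b(h)$ decays. By Lemma \ref{lem-coer}, $h(t)=k(t)+h^\perp(t)$ with $k(t)\in\ker L$ and $h^\perp(t)$ bounded in $H$ for $t\ge0$. For each $\varphi\in C_0^\infty$, the derivative $\partial_t\tbr{h,\varphi}=\tbr{Ah^\perp,\varphi}$ is bounded. Since $\ker L$ is finite dimensional, we conclude that $\norm{h(t)}_H=O(1+t)$.

The operator $B=e^A\Pi$ is a compact perturbation of an isometry. So the spectrum of its complexification outside the closed unit disc consists of isolated eigenvalues of finite multiplicity. If there were such an eigenvalue, its Riesz projection would not vanish on some Schwartz function $h_0$. Then $B^nh_0=e^{nA}\Pi h_0$ would grow exponentially in $X$, contrary to the previous paragraph. Thus the spectral radius of $B$ is at most $1$.
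\qed

\medskip
By Lemma \ref{lem-growth} we can fix an integer $T\ge1$ such that
\begin{equation}\label{mukappa}
\mu:=e^{e_0T}\ge8\kappa,\qquad\kappa:=\max\{1,\,2\norm\Pi\norm{e^{TA}\Pi}\}.
\end{equation}
Let $K\ge1$ be a constant, which will be specified in Section 4. The constants below may depend on $T$ and $K$. We define an equivalent norm $|\cdot|$ on $X$ and a cone by
\[
|h|_+=|a(h)|,\qquad|h|_0=K^{-1}\norm{\Pi h}_X,\qquad|h|=|h|_++|h|_0,
\]
\[
\Cc=\{h\in X\setminus\{0\};\ |h|_0\le|h|_+\}.
\]

\begin{definition}
A bounded operator $\Tc$ on $X$ is \emph{admissible} if for all $h\in X$
\[
|a(\Tc h)-\mu a(h)|\le\tfrac14|h|,\qquad|\Tc h|_0\le\kappa|h|_0+\tfrac14|h| .
\]
\end{definition}

\begin{lemma}\label{lem-cone}
Let $h_{n+1}=\Tc_nh_n$ with admissible $\Tc_n$.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item If $h_n\in\Cc$, then $\mu/2\le a(h_{n+1})/a(h_n)\le2\mu$ and $|h_{n+1}|_0\le\frac12|h_{n+1}|_+$. In particular $h_{n+1}\in\Cc$.
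\item If $h_n\notin\Cc$, then $|h_n|\le2(2\kappa)^n|h_0|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $|h_n|\le2|h_n|_+$. This gives the bounds on $a$, and also $|h_{n+1}|_0\le2\kappa|h_n|_+\le\frac\mu4|h_n|_+$. In (ii), part (i) shows that none of $h_0,\dots,h_n$ is in $\Cc$. So $|h_j|\le2|h_j|_0$ for $j\le n$, and $|h_{j+1}|_0\le2\kappa|h_j|_0$.
\end{proof}

Let $c_T=T^{-1/q}\inf_{c\in\R}\norm{e^{e_0s}-c}_{L^q(0,T)}$, which is positive.

\begin{lemma}\label{lem-adm}
There are $r,\delta_2>0$ with the following property. Let $\varrho(k,\id)\le r$ and $\varrho(k',\id)\le r$. Let $v,\tilde v$ be solutions on $[0,T]$ with
\[
\norm{v-W}_{S([0,T])}<\delta_2,\qquad\norm{\tilde v-kW}_{S([0,T])}<\delta_2,
\]
and let $V=V[v,\tilde v]$. Then $(k')^{-1}\Theta_V(T)$ is admissible, and
\begin{equation}\label{aexp}
|a(\Theta_V(s)h)-e^{e_0s}a(h)|\le\tfrac14c_T|h|\qquad(0\le s\le T,\ h\in X).
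\end{equation}
Moreover, $\varrho(k,\id)\le r$ implies $\lambda(k)^2\ge2/3$.
\end{lemma}

\begin{proof}
Let $o(1)$ refer to $r,\delta_2\to0$. By Lemma \ref{lem-lin}, $\Theta_V(s)=e^{sA}+o(1)$ in operator norm, uniformly for $s\in[0,T]$. This gives \eqref{aexp} and
\[
\Theta_V(T)h=\mu a(h)Y_++e^{TA}\Pi h+o(1)|h| .
\]
Since $Y_+$ and $LY_-$ are Schwartz functions, $(k')^{-1}Y_+=Y_++o(1)$ in $X$ and $a\circ(k')^{-1}=a+o(1)$ in $X^*$. Also $\norm{(k')^{-1}}\le2$ by \eqref{gX}. Admissibility now follows from the definition of $\kappa$.
\end{proof}

The next definition requires no smallness in $H$.

\begin{definition}
A solution $u$ is \emph{$\delta$-close at time $t$ in the frame $g$} if
\[
t+2T\lambda(g)^2<T_+\qquad\text{and}\qquad\norm{u_{t,g}-W}_{S([0,2T])}<\delta .
\]
It is \emph{$\delta$-dominated from time $t_0$}, where $t_0<T_+$, if at every $t\in[t_0,T_+)$ it is $\delta$-close in some frame.
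\end{definition}

For fixed $t$, being $\delta$-close is an open condition on $g$. By Proposition \ref{prop-cauchy} it is also an open condition on $u(0)\in H$.

\begin{lemma}\label{lem-frame}
If $\delta$ is small enough, the following holds. Let $u$ be $\delta$-close at time $t$ in the frame $g$, and at time $t+s\lambda(g)^2$ in the frame $g'$, where $0\le s\le3T/2$. Then $\varrho(g,g')\le r/3$.
\end{lemma}

\begin{proof}
Let $k=g^{-1}g'$ and $\ell=\lambda(k)$. In the $S$ norm, $u_{t,g}$ is within $\delta$ of $W$ on $[s,2T]$, and within $\delta$ of $kW$ on $[s,s+2T\ell^2]$. These intervals overlap in length at least $\frac T2\min\{1,\ell^2\}$. Hence
\[
\min\{1,\ell\}^{2/q}\norm{W-kW}_{L^q}\lesssim\delta .
\]
The left hand side is continuous in $k$ and positive for $k\ne\id$. Since $\norm{kW}_{L^q}=\ell^{-2/q}\norm W_{L^q}$, it tends to $\norm W_{L^q}$ as $\ell\to0$ or $\ell\to\infty$. It also stays away from zero when $\log\ell$ is bounded and the translation parameter tends to infinity. Thus $k\to\id$ as $\delta\to0$.
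\end{proof}

The following proposition is the main estimate of this paper.

\begin{proposition}\label{prop-key}
There is $\delta_0\in(0,\delta_2]$, for which Lemma \ref{lem-frame} holds, with the following property. Let $u$ and $\tilde u$ be $\delta_0$-dominated from time $t_0$, and let both be $\delta_0$-close at time $t_0$ in the same frame $g_0$. Then
\[
g_0^{-1}(\tilde u(t_0)-u(t_0))\notin\Cc .
\]
\end{proposition}

\proof
Suppose not, and put $\tilde g_0=g_0$. We construct inductively $t_n,g_n,\tilde g_n$ such that $u$ and $\tilde u$ are $\delta_0$-close at time $t_n$ in the frames $g_n$ and $\tilde g_n$ respectively, and
\begin{equation}\label{induct}
\varrho(g_n,\tilde g_n)\le r,\qquad w_n:=g_n^{-1}(\tilde u(t_n)-u(t_n))\in\Cc .
\end{equation}
Assume this for some $n$, and let $k=g_n^{-1}\tilde g_n$. Since $\lambda(k)^2\ge2/3$, Lemma \ref{lem-adm} applies to $v=u_{t_n,g_n}$ and $\tilde v=\tilde u_{t_n,g_n}$. Their difference $w(s)=\Theta_V(s)w_n$ satisfies
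\begin{equation}\label{wk}
\norm{w-(kW-W)}_{S([0,T])}\le2\delta_0 .
\end{equation}
Hence $a(w(s))$ is within $O(\delta_0)$ of a constant in $L^q(0,T)$. On the other hand, \eqref{aexp} and $|w_n|\le2|w_n|_+$ show that its distance from the constants is at least $\frac12T^{1/q}c_T|w_n|_+$. Therefore
\begin{equation}\label{bound}
|w_n|\lesssim\delta_0 .
\end{equation}
By Lemma \ref{lem-lin}, $\norm{w(s)}_X\lesssim\delta_0$ on $[0,T]$. Together with \eqref{wk} this gives $|\tbr{kW-W,\varphi}|\le C_\varphi\delta_0$ for each $\varphi\in C_0^\infty$, where $C_\varphi$ does not depend on $n$ or on the solutions. The set $\{k;\ r/3\le\varrho(k,\id)\le r\}$ is compact, and $kW\ne W$ on it. So $\varrho(g_n,\tilde g_n)\le r/3$ if $\delta_0$ is small.

Put $t_{n+1}=t_n+T\lambda(g_n)^2$. Since $t_{n+1}\le t_n+\frac32T\lambda(\tilde g_n)^2$, this time is in the lifespan of both solutions. Choose frames $g_{n+1},\tilde g_{n+1}$ in which they are $\delta_0$-close at time $t_{n+1}$. Lemma \ref{lem-frame} gives $\varrho(g_n,g_{n+1})\le r/3$ and $\varrho(\tilde g_n,\tilde g_{n+1})\le r/3$. Hence $\varrho(g_{n+1},\tilde g_{n+1})\le r$. Finally,
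\[
w_{n+1}=(g_n^{-1}g_{n+1})^{-1}\Theta_V(T)w_n,
\]
and this operator is admissible. By Lemma \ref{lem-cone}, $w_{n+1}\in\Cc$, which completes the induction.

The same lemma gives $|w_n|_+\ge(\mu/2)^n|w_0|_+\to\infty$, contradicting \eqref{bound}.
\qed

\section{Construction of the center stable manifold}

For a solution in $N(\delta_1)$ we abbreviate $a(t)=a(h(t))$ and $b(t)=b(h(t))$, where $h$ is given by Lemma \ref{lem-mod}. The first lemma says that a solution can leave only through the unstable mode.

\begin{lemma}\label{lem-exit}
There is $C_0$ such that the following holds for all sufficiently small $\delta\in(0,\delta_1)$. Let $u(0)\in N(\delta)$, and let $R>0$ satisfy
\begin{equation}\label{R}
E(u)-E(W)\le R^2,\qquad|b(0)|\le R .
\end{equation}
Let $[0,t_*)$ be the maximal interval on which $u(t)\in N(\delta)$. Then
\begin{equation}\label{hm}
D(u(t))\le C_0\max\{R,|a(t)|\}\qquad(0\le t<t_*).
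\end{equation}
If $|a(t_1)|\ge R$ for some $t_1<t_*$, then $|a|$ is increasing on $[t_1,t_*)$, and $t_*<T_+$.
\end{lemma}

\begin{proof}
Let $m=\max\{R,|a|\}$. By \eqref{energy}, the errors in \eqref{ode} are at most $\frac{e_0}4\max\{m,|b|\}$ when $\delta$ is small. Consider an interval starting at $0$ on which $|b|\le2m$. There $\partial_s|a|\ge\frac{e_0}2|a|$ whenever $|a|\ge R$, so $m$ is nondecreasing. Also $|b|$ is decreasing whenever $|b|\ge m$. Hence $|b|\le m$ on this interval, and by continuity on all of $[0,t_*)$. Now \eqref{energy} gives \eqref{hm}.

After $t_1$, $|a|$ grows exponentially in $s$, while $|a|\lesssim\delta$. So $s$ is bounded on $[0,t_*)$, and $t_*<T_+$ by Lemma \ref{lem-mod}.
\end{proof}

We now fix $K=\max\{1,C_0\norm\Pi\}$, and then $r$ and $\delta_0$ as in Section 3. We fix $\delta$ so small that Lemma \ref{lem-exit} holds and
\begin{equation}\label{closeH}
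\norm{g^{-1}u(t)-W}_H\le\delta\ \Longrightarrow\ u\text{ is $\delta_0$-close at time $t$ in the frame $g$}.
\end{equation}
This is possible by Proposition \ref{prop-cauchy}. Choose $C_1\ge1$ such that, for $u(0)\in N(\delta)$, every $R>0$ with $R\ge C_1D(u(0))$ satisfies \eqref{R} and $|a(0)|<R$. Choose $\varepsilon_1\in(0,\delta)$ with $C_0C_1\varepsilon_1<\delta$.

Let $\M^1$ be the set of data in $N(\varepsilon_1)$ for which $t_*=T_+$. For the other data in $N(\varepsilon_1)$ we have $D(u(t_*))=\delta$, so $|a(t_*)|>C_1\varepsilon_1$ by \eqref{hm}. Let $\Omega^1_\pm$ be the set of these data with $\pm a(t_*)>0$. All three sets are $\G$-invariant, and $\G W\subset\M^1$.

The sets $\Omega_\pm^1$ are open. Indeed, by Lemma \ref{lem-exit}, a datum in $N(\varepsilon_1)$ belongs to $\Omega^1_\pm$ if and only if $\pm a(t_1)>C_1\varepsilon_1$ for some $t_1<t_*$. This is an open condition.

On $\M^1\setminus\G W$, Lemma \ref{lem-exit} with $R=C_1D(u(0))$ shows that $|a(t)|<R$ for all $t$. Thus, on $\M^1$,
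\begin{equation}\label{stab}
D(u(t))\le C_0C_1D(u(0))\qquad(0\le t<T_+).
\end{equation}

\begin{proposition}\label{prop-graph}
There are $\rho,c>0$ and a function $\Phi$ from $B=\{\psi\in H;\ a(\psi)=0,\ \norm\psi_H<c\rho\}$ to $(-\rho,\rho)$ with the following property. For $\psi\in B$ and $|\alpha|\le\rho$, the function $W+\alpha Y_++\psi$ belongs to $\Omega_-^1$, $\M^1$ or $\Omega_+^1$ according as $\alpha<\Phi(\psi)$, $\alpha=\Phi(\psi)$ or $\alpha>\Phi(\psi)$. Moreover, $\Phi(0)=0$ and
\begin{equation}\label{Lip}
|\Phi(\psi)-\Phi(\psi')|\le K^{-1}\norm{\psi-\psi'}_X .
\end{equation}
\end{proposition}

\begin{proof}
Let $c\le1$, and let $\rho$ be so small that all these functions are within $\varepsilon_1$ of $W$ in $H$. Consider $u(0)=W\pm\rho Y_++\psi$. Its frame $g$ in Lemma \ref{lem-mod} satisfies $\varrho(g,\id)\lesssim\rho$. Since $a$ and $b$ vanish on $\ker L$, and $\tbr{LY_+,Y_+}=0$, we get
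\[
a(0)=\pm\rho+O(\rho^2),\qquad b(0)=O(c\rho+\rho^2),\qquad E(u)-E(W)=O(c\rho^2)+o(\rho^2).
\]
We take first $c$ and then $\rho$ small. Then \eqref{R} holds with $R=\rho/2$, and $\pm a(0)>R$. By Lemma \ref{lem-exit}, $u(0)\in\Omega^1_\pm$. As $\Omega^1_\pm$ are open and disjoint, for each $\psi\in B$ some $\alpha\in(-\rho,\rho)$ gives a point of $\M^1$.

Let $W+\alpha Y_++\psi$ and $W+\alpha'Y_++\psi'$ be two points of $\M^1$ with $\psi,\psi'\in B$ and $|\alpha|,|\alpha'|\le\rho$. By \eqref{closeH}, their solutions are $\delta_0$-dominated from time $0$, and $\delta_0$-close at time $0$ in the frame $\id$. Proposition \ref{prop-key} gives $|\alpha-\alpha'|\le K^{-1}\norm{\psi-\psi'}_X$. This proves the uniqueness of $\alpha=\Phi(\psi)$, and \eqref{Lip}. The statement about the two sides follows by connectedness.
\end{proof}

Next we follow the solutions off the manifold. The form $\tbr{f'(W)w,w}$ is compact on $H$. A bounded sequence in $H$ which tends to $0$ in $X$ tends to $0$ weakly in $H$. Hence $\tbr{Lw,w}\ge\frac34\norm w_H^2-C\norm w_X^2$. By the continuity of $E''$, there is $\delta_3>0$ such that
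\begin{equation}\label{garding}
\tfrac14\norm w_H^2\le E(v+w)-E(v)-\tbr{E'(v),w}+C\norm w_X^2
\end{equation}
whenever $v$ and $v+w$ are within $\delta_3$ of $W$ in $H$.

\begin{proposition}\label{prop-shadow}
Let $\tau$ be in the lifespan of $U^\pm$, and let $\eta>0$. There is $\varepsilon>0$ such that each solution with $u(0)\in\Omega^1_\pm\cap N(\varepsilon)$ satisfies $\norm{g^{-1}u(t)-U^\pm(\tau)}_H<\eta$ for some $t\in[0,T_+)$ and $g\in\G$.
\end{proposition}

\proof
Write $U=U^\pm$. Let $u_n(0)\in\Omega_\pm^1$ with $R_n=C_1D(u_n(0))\to0$. It suffices to find a subsequence for which the conclusion holds. We consider the first time at which $a=\pm R_n$, and we pass to the frame given by Lemma \ref{lem-mod} at that time. By \eqref{hm} we may thus assume that
\[
u_n(0)=W+w_0,\qquad a(w_0)=\pm R_n,\qquad\norm{w_0}_H\le C_0R_n,\qquad E(u_n)-E(W)\le R_n^2 .
\]
Our choice of $K$ gives $w_0\in\Cc$. From now on the frame is fixed.

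Choose $\delta_4\le\min\{\delta,\delta_3\}$ such that $\norm{v(0)-W}_H\le\delta_4$ implies $\norm{v(T)-W}_H\le\delta_3$ for every solution $v$. Put $w_j=u_n(jT)-W$, and suppose that $\norm{w_i}_H\le\delta_4$ for $i<j$. We apply Lemmas \ref{lem-adm} and \ref{lem-cone} to the pair $W,u_n$. They show that $w_j\in\Cc$, and that each step multiplies $a$ by a factor in $[\mu/2,2\mu]$. In particular $|w_j|_+\ge R_n$. Then \eqref{garding} with $v=W$ gives
\[
\norm{w_j}_H\lesssim R_n+\norm{w_j}_X,\qquad\text{hence}\qquad\norm{w_j}_H\le C_2|w_j|_+ .
\]
Fix a small $\beta>0$ with $2\mu C_2\beta\le\delta_4$. For large $n$ the induction continues up to the first index $m=m_n$ with $|w_m|_+\ge\beta$. We have $|w_m|_+\le2\mu\beta$, $m_n\to\infty$, and $\norm{w_0}_H\lesssim(\mu/2)^{-m}$.

If $\beta$ is small, Proposition \ref{prop-spec} (iii) and the intermediate value theorem give $\tau_n\le\tau$ such that
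\[
a(U(\tau_n)-W)=a(w_m),\qquad\beta/2\le e^{e_0\tau_n}\le4\mu\beta,
\]
and $\norm{U(t)-W}_H\le Ce^{e_0t}\le\delta_4$ for $t\le\tau_n$. The differences
\[
z_j=u_n(jT)-U(\tau_n-(m-j)T),\qquad0\le j\le m,
\]
are related by admissible operators. Since $a(z_m)=0$, we have $z_m\notin\Cc$. Lemma \ref{lem-cone} (ii) and \eqref{mukappa} yield
\[
|z_m|\le2(2\kappa)^m|z_0|\lesssim(4\kappa/\mu)^m\le2^{-m}\to0 .
\]
In particular $z_m\to0$ weakly in $H$. Along a subsequence $\tau_n\to\tau_\infty\le\tau$, so $E'(U(\tau_n))$ converges strongly. Applying \eqref{garding} with $v=U(\tau_n)$ and $w=z_m$, and using $E(U)=E(W)$, we obtain $\norm{z_m}_H\to0$. Thus $u_n(m_nT)\to U(\tau_\infty)$ in $H$. By Proposition \ref{prop-cauchy}, $u_n(m_nT+\tau-\tau_\infty)\to U(\tau)$.
\qed

\medskip
By Propositions \ref{prop-cauchy} and \ref{prop-spec} (iii), all data sufficiently close to $U^-(0)$ scatter. So Proposition \ref{prop-shadow} gives $\varepsilon_0\le\varepsilon_1$ such that all data in $\Omega_-^1\cap N(\varepsilon_0)$ scatter. We also take $\varepsilon_0$ so small that the ball of radius $\varepsilon_0$ around $W$ is contained in $\{W+\alpha Y_++\psi;\ |\alpha|<\rho,\ \psi\in B\}$. We define
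\[
\M=\M^1\cap N(\varepsilon_0),\qquad\Omega_\pm=\Omega^1_\pm\cap N(\varepsilon_0).
\]
Then (ii)--(v) of Theorem \ref{thm-main} follow from the definitions, \eqref{stab} and Proposition \ref{prop-shadow}. The group $\G$ acts by linear isometries. So, by Proposition \ref{prop-graph}, part (i) follows once we show that $\Phi$ is $C^1$ with $\Phi'(0)=0$.

\section{Smoothness of the center stable manifold}

As in \cite{KNS}, the tangent space is identified as the set of solutions of the linearized equation which do not grow at the unstable rate.

Fix $\psi\in B$, and let $u$ be the solution with data $W+\Phi(\psi)Y_++\psi$. Put $t_0=0$, $g_0=\id$ and $t_{n+1}=t_n+T\lambda(g_n)^2$, where $g_n$ is a frame in which $u$ is $\delta_0$-close at time $t_n$. By Lemmas \ref{lem-adm} and \ref{lem-frame}, the operators
\[
\Tc_n=(g_n^{-1}g_{n+1})^{-1}\Theta_{V_n}(T),\qquad V_n=f'(u_{t_n,g_n}),
\]
are admissible. Let $\Tc^{(n)}=\Tc_{n-1}\cdots\Tc_0$.

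\begin{lemma}\label{lem-tangent}
There is a linear functional $l$ on $\Pi X$, with $|l(\chi)|\le K^{-1}\norm\chi_X$, such that $\Tc^{(n)}(l(\chi)Y_++\chi)\notin\Cc$ for all $n\ge0$ and $\chi\in\Pi X$. If $\psi=0$, then $l=0$.
\end{lemma}

\begin{proof}
Let $F$ be the set of $h\in X$ whose orbit $\Tc^{(n)}h$ never meets $\Cc$. By Lemma \ref{lem-cone}, the orbits of the elements of $F$ are $O((2\kappa)^n)$, and all other orbits grow at least like $(4\kappa)^n$. Hence $F$ is a linear subspace, and $Y_+\notin F$.

Fix $\chi\in\Pi X$. Consider the two sets of $\alpha\in\R$ for which the orbit of $\alpha Y_++\chi$ meets $\Cc$ with $a>0$, respectively with $a<0$. By Lemma \ref{lem-cone} (i) they are open and disjoint, and neither is empty. So $\alpha Y_++\chi\in F$ for some $\alpha$. Thus $F$ is the graph of a linear functional $l$, and the bound follows from $F\cap\Cc=\emptyset$.

If $\psi=0$, then $u=W$ and we take $g_n=\id$. Then $\Tc_n=e^{TA}$ preserves $\Pi X$, so $F=\Pi X$.
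\end{proof}

\begin{proposition}\label{prop-C1}
As $\psi',\psi''\to\psi$ in $B$, in the norm of $H$, we have
\[
\Phi(\psi'')-\Phi(\psi')-l(\psi''-\psi')=o(\norm{\psi''-\psi'}_X).
\]
Consequently $\Phi$ is $C^1$ on $B$, and $\Phi'(0)=0$.
\end{proposition}

\begin{proof}
Let $u',u''$ be the solutions on $\M^1$ corresponding to $\psi',\psi''$, and let $w_n=g_n^{-1}(u''(t_n)-u'(t_n))$. Fix $n\ge1$. By \eqref{Lip}, $u'(0)$ and $u''(0)$ converge to $u(0)$ in $H$. So both solutions are eventually $\delta_0$-close at time $t_n$ in the frame $g_n$, and Proposition \ref{prop-key} gives $w_n\notin\Cc$. Moreover, Proposition \ref{prop-cauchy} and Lemma \ref{lem-lin} give
\[
w_n=\Tc^{(n)}w_0+o(|w_0|).
\]
Write $w_0=h+\nu Y_+$, where $h=l(\psi''-\psi')Y_++\psi''-\psi'$. Then $\nu$ is the quantity to be estimated, and $|h|\le2|w_0|$. By Lemmas \ref{lem-cone} and \ref{lem-tangent},
\[
|\Tc^{(n)}h|\le4(2\kappa)^n|w_0|,\qquad|\Tc^{(n)}Y_+|_+-|\Tc^{(n)}Y_+|_0\ge\tfrac12(\mu/2)^n .
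\]
Therefore
\[
0\ge|w_n|_+-|w_n|_0\ge\tfrac12(\mu/2)^n|\nu|-4(2\kappa)^n|w_0|-o(|w_0|).
\]
By \eqref{mukappa}, $|\nu|\le(8\cdot2^{-n}+o(1))|w_0|$. Since $n$ is arbitrary and $|w_0|\lesssim\norm{\psi''-\psi'}_X$, the estimate follows.

As $\norm\cdot_X\le\norm\cdot_H$, the function $\Phi$ is strictly differentiable at every point of $B$. Hence it is $C^1$. Lemma \ref{lem-tangent} gives $\Phi'(0)=0$.
\end{proof}

This completes the proof of Theorem \ref{thm-main}.

\section{Solutions with large energy}

Theorem \ref{thm-large} is a consequence of Proposition \ref{prop-key} and the following lemma.

\begin{lemma}\label{lem-dom}
If $u$ satisfies \eqref{resol}, then $u$ is $\delta_0$-close at time $t$ in the frame $g(t)$ for all $t$ sufficiently near $T_+$.
\end{lemma}

\begin{proof}
The remainder $h(t)=g(t)^{-1}u(t)-W$ is bounded in $H$ as $t\to T_+$. Put $\lambda=\lambda(g(t))$ and $\lambda_j=\lambda(g_j(t))$. By scaling and the Strichartz estimate,
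\[
\norm{e^{is\Delta}h(t)}_{S([0,2T])}\le\sum_{j=1}^J\norm{e^{is\Delta}\varphi_j}_{S([0,2T\lambda^2/\lambda_j^2])}+\norm{e^{is\Delta}v(t)}_{S([0,2T\lambda^2])}+o(1).
\]
The sum tends to $0$, because $\lambda/\lambda_j\to0$. If $T_+=\infty$, the next term is at most $\norm{e^{is\Delta}v_*}_{S([t,\infty))}$, which tends to $0$. If $T_+<\infty$, it tends to $0$ because $\lambda\to0$. Now we apply Proposition \ref{prop-cauchy} to $u_{t,g(t)}$ and the stationary solution $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-large}]
Let $\G_0$ be a countable dense subset of $\G$. For rational $t_0>0$ and $g\in\G_0$, let $\mathcal B_{t_0,g}$ be the set of data whose solution is $\delta_0$-dominated from time $t_0$ and $\delta_0$-close at time $t_0$ in the frame $g$. Closeness is an open condition on the frame, so by Lemma \ref{lem-dom} these countably many sets cover $\mathcal B$. Since $H$ is separable, it suffices to show that each $\mathcal B_{t_0,g}$ is contained in a Lipschitz hypersurface near each of its points.

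Let $u(0)\in\mathcal B_{t_0,g}$. The operator $g^{-1}\Theta_{f'(u)}(t_0)$ is invertible on $X$, and $H$ is dense in $X$. So it maps some unit vector $e\in H$ into the interior of $\Cc$. By Proposition \ref{prop-cauchy} and Lemma \ref{lem-lin}, there are $c>0$ and a neighborhood $\mathcal U$ of $u(0)$ in $H$ such that
\[
g^{-1}\Theta_{V[u',u'']}(t_0)(e+\chi)\in\Cc\qquad\text{if }\ u'(0),u''(0)\in\mathcal U\ \text{ and }\ \norm\chi_H\le c .
\]
Let $u'(0),u''(0)\in\mathcal U\cap\mathcal B_{t_0,g}$, and write $u''(0)-u'(0)=\alpha e+\chi$ with $\chi\perp e$. If $\alpha\ne0$ and $\norm\chi_H\le c|\alpha|$, then $g^{-1}(u''(t_0)-u'(t_0))\in\Cc$, which contradicts Proposition \ref{prop-key}. Hence $|\alpha|\le c^{-1}\norm\chi_H$. So $\mathcal U\cap\mathcal B_{t_0,g}$ is the graph of a Lipschitz function on a subset of $e^\perp$. This function extends to a Lipschitz function on $e^\perp$.

A Lipschitz hypersurface is closed and nowhere dense. Each line whose direction is sufficiently near $e$ meets it at most once. The Cameron--Martin space of a nondegenerate Gaussian measure is dense, so it contains such a direction. The conditional measures on the corresponding lines have no atoms, and hence the hypersurface is a null set.

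In the radial case we take $\G_0$ dense in the subgroup without translations. The propagators and their inverses preserve radial functions, and $Y_+$ is radial. So $e$ can be chosen radial, and the same argument applies.
\end{proof}

\end{document}
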